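\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\title[Locally connected hull and thin spectrum]
{Almost periodic Jacobi matrices with a locally connected hull
and a thin spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a quasi periodic Jacobi matrix with H\"older continuous
coefficients and a Diophantine frequency vector of any dimension. We prove
that if the Lyapunov exponent is positive at one point of the spectrum, then
it is positive on a part of the spectrum of positive Lebesgue measure. Hence
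Simon's conjecture, that the exponent vanishes on a spectrum of measure zero,
holds for these matrices, although it fails for $p$-adic hulls. For merely
continuous coefficients on any locally connected hull, one such point forces
the spectrum to have upper box dimension one. It follows that the real Julia
set of an expanding polynomial is never the spectrum of a continuous quasi
periodic Jacobi matrix.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact metrizable abelian group, let $\alpha\in G$ have dense
multiples, and let $p>0$ and $q$ be real continuous functions on $G$. For
$\omega\in G$ define $J(\omega):l^2(\ZZ)\to l^2(\ZZ)$ by
$$
J(\omega)|n\rangle=p_n|n-1\rangle+q_n|n\rangle+p_{n+1}|n+1\rangle,
$$
where $p_n=p(\omega+n\alpha)$, $q_n=q(\omega+n\alpha)$. Every almost periodic
Jacobi matrix with $\inf p_n>0$ is of this form, with $G$ its hull, that is,
the norm closure of its shifts. A totally disconnected $G$ gives limit
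periodic matrices, and $G=\TT^d=\RR^d/\ZZ^d$ gives quasi periodic ones. The
case $p\equiv1$ is the Schr\"odinger operator.

We use the following standard facts \cite{CS,Te}. The spectrum $\Sigma$ of
$J(\omega)$ does not depend on $\omega$. Let $\mu^\omega_n$ be the spectral
measure of the vector $|n\rangle$, and let $d\omega$ be the Haar measure. The
density of states $\nu=\int\mu_0^\omega\,d\omega$ has support $\Sigma$ and no
atoms. The Lyapunov exponent satisfies the Thouless formula
\begin{equation}\label{thouless}
L(E)=\int\log|\lambda-E|\,d\nu(\lambda)-\int\log p\,d\omega\ \ge0,
\qquad E\in\RR.
\end{equation}
By the gap labelling theorem \cite{JoM,DS,DFZ}, for real $E\notin\Sigma$
there is a continuous character $\chi$ of $G$ with
\begin{equation}\label{label}
e^{2\pi i\,\nu((-\infty,E])}=\chi(\alpha).
\end{equation}
On $\TT^d$ this reads $\nu((-\infty,E])\equiv k\cdot\alpha \bmod 1$, and
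$k\in\ZZ^d$ is called the label of the gap. Distinct bounded gaps have
distinct nonzero labels.

Which thin spectra go with which hulls? Peherstorfer, Volberg and Yuditskii
\cite{PVY} realized every group $\varprojlim\ZZ/d_1\cdots d_k\ZZ$ as the hull
of a matrix whose spectrum is a Cantor set cut out by expanding polynomials.
The model case is a real Julia set \cite{BBM}, where $L=0$ on $\Sigma$. The
same vanishing holds for the critical almost Mathieu operator. Simon
\cite[Section 8]{Si} conjectured that for an ergodic Jacobi matrix
$|\Sigma|=0$ always forces $L=0$ on $\Sigma$; here $|\cdot|$ is the Lebesgue
measure. Avila \cite{Av} disproved this with limit periodic potentials. Also,
P\"oschel's inverse theorem \cite{Po} gives limit periodic operators with
$L>0$ whose spectrum is a dilate of the ternary Cantor set.

We show that the situation on a torus is the opposite. Recall that
$\alpha\in\TT^d$ is Diophantine if
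$\dist(k\cdot\alpha,\ZZ)\ge c|k|^{-\sigma}$ for some $c,\sigma>0$ and all
$k\in\ZZ^d\setminus\{0\}$. The main result is the following.

\begin{theorem}\label{main}
Let $G=\TT^d$, let $\alpha$ be Diophantine, and let $p,q$ be H\"older
continuous with any positive exponent. If $y\in\Sigma$ and $L(y)>0$, then
there are intervals $I_m$, each having $y$ as an endpoint, such that
$|I_m|\to0$ and
$$
\frac{|\{E\in I_m\cap\Sigma:\ L(E)>0\}|}{|I_m|}\to1.
$$
In particular, if $|\Sigma|=0$, then $L=0$ at every point of $\Sigma$.
\end{theorem}

The proof rests on a statement that needs neither regularity nor arithmetic.
It applies to every minimal translation of a torus of finite or infinite
dimension.

\begin{theorem}\label{key}
Let $G$ be locally connected, $y\in\Sigma$ and $L(y)>0$. Let
$W_0\supset W_1\supset\dots$ be open intervals containing $y$, with
$|W_j|\to0$ and $\delta_j:=\dist(\partial W_j,\Sigma)>0$. Then
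$$
\sum_j\nu(W_j)\log\frac1{\delta_{j+1}}=\infty.
$$
\end{theorem}

\begin{corollary}\label{box}
Let $G$ be locally connected, $y\in\Sigma$ and $L(y)>0$. For every $K>1$
there are arbitrarily small $\epsilon>0$ such that one of the intervals
$(y-\epsilon,y)$, $(y,y+\epsilon)$ lies in the $\epsilon^K$-neighborhood of
$\Sigma$. Consequently, if $G$ is locally connected and $\Sigma$ has upper
box dimension less than one, then $L=0$ on $\Sigma$ and $\nu$ is the
equilibrium measure of $\Sigma$.
\end{corollary}

P\"oschel's example shows that the assumption on $G$ cannot be dropped. The
next corollary shows that the matrices of \cite{BBM,PVY} with a Julia set
spectrum have no quasi periodic counterpart.

\begin{corollary}\label{julia}
Let $T$ be a real polynomial of degree at least two such that
$T^{-1}([-1,1])\subset[-1,1]$ and no critical value lies in $[-1,1]$. If
$\Sigma$ is the Julia set of $T$, then $G$ is not locally connected.
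\end{corollary}

The second ingredient of Theorem \ref{main} bounds a gap by its label.

\begin{theorem}\label{gaps}
Let $G,\alpha,p,q$ be as in Theorem \ref{main}, and let $y\in\Sigma$,
$L(y)>0$, $\kappa>0$. There are $r,C>0$ and $0<\theta<L(y)$ with the
following property. If $E$ lies in a bounded gap with label $k$, $|E-y|<r$
and $L(E)>L(y)-\theta$, then
$$
|k|\le C\dist(E,\Sigma)^{-\kappa}.
$$
In particular, if $L$ is continuous on $\RR$ and positive on $\Sigma$, then
the length of the gap with label $k$ decays faster than any power of $|k|$.
\end{theorem}

Let us compare this with earlier work. For real analytic potentials and
Diophantine frequencies, positivity of $|\Sigma|$ in the regime $L>0$ goes
back to Bourgain \cite{Bo}. Much finer results in that class are in
\cite{DGSV,GSV}; they rely on large deviation estimates. In finite smoothness,
the spectrum in this regime has been described for cosine-like potentials at
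large coupling \cite{Sin,WZ,FV}. Jitomirskaya and Mavi \cite{JM} proved that,
for one frequency and H\"older exponent above $1/2$, the measure of the
spectrum in the regime $L>0$ is the limit of the measures for periodic
approximants; see also \cite{HJ}. This gives no lower bound on the limit. As
far as we know, positivity of $|\Sigma|$ was open even for general $C^\infty$
potentials on the circle. In that class the Lyapunov exponent of a cocycle can
be discontinuous \cite{WY}, so the analytic methods do not carry over. We do
not decide whether Theorem \ref{main} holds for Liouville frequencies or for
merely continuous coefficients.

The idea of Theorem \ref{key} is as follows. Suppose that the series
converges. Most sites then insulate the states with energies in $W_1$. The
number of such states between two insulating sites is an integer, so it cannot
change while $\omega$ moves in a small connected set $B$. Stretches free of
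these states therefore stay free, and they insulate the states in $W_2$, and
so on. The set $B$ does not shrink in this process. In the end every orbit is
insulated with bounded spacing, which leaves no room for spectrum at $y$.

The integrality used here is the one behind Thouless's quantized pump
\cite{Th}. In Theorem \ref{gaps} we use Furman's uniform upper bound \cite{Fu}
to make nearly maximal growth stable under perturbation, as in \cite{JM}. The
degree of an invariant section was used to estimate gaps in \cite{LYZZ}, in
the almost reducible regime.

\section{Cuts}

Multiplying $J$ by a constant does not affect the statements above, so from
now on $\|J(\omega)\|\le1/4$. Intervals of sites are intervals in $\ZZ$. For
$z\notin\Sigma$ put
$$
g_{ab}(z)=\langle a|(J(\omega)-z)^{-1}|b\rangle,\qquad
\ell_z(\omega)=\int\log|\lambda-z|\,d\mu_0^\omega(\lambda)-\log p(\omega).
$$
The first lemma is a local form of the Thouless formula. It holds for every
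$\omega$.

\begin{lemma}\label{green}
There is a constant $C_0$, depending only on $\min p$, such that for
$a\le b$, $z\notin\Sigma$ and $|z|\le1/2$,
$$
|g_{ab}(z)|\le\frac{C_0}{\dist(z,\Sigma)^{2}}
\exp\Big(-\sum_{n=a}^b\ell_z(\omega+n\alpha)\Big).
$$
\end{lemma}

\begin{proof}
Consider
$$
h(z)=\log|g_{ab}(z)|-\sum_{n=a+1}^b\log p_n
+\sum_{n=a}^b\int\log|\lambda-z|\,d\mu^\omega_n(\lambda).
$$
This function is subharmonic off $\Sigma$, and $h(\bar z)=h(z)$. It tends to
zero at infinity, because $g_{ab}(z)\sim-p_{a+1}\cdots p_b\,z^{-(b-a+1)}$.

For $\im z>0$ and $m\le n$ we have $g_{mn}=u_-(m)u_+(n)$, where $u_\pm$ are
suitably normalized Weyl solutions, which have no zeros. Hence
$$
\frac{g_{an}g_{nb}}{g_{ab}}=
\begin{cases}
g_{na}^2/g_{aa},&n<a,\\
g_{nn},&a\le n\le b,\\
g_{nb}^2/g_{bb},&n>b.
\end{cases}
$$
Since $g_{ab}'=\sum_ng_{an}g_{nb}$, in the upper half-plane $h$ is the real
part of an analytic function $H$ with
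$$
H'=\frac{g_{ab}'}{g_{ab}}-\sum_{n=a}^bg_{nn}
=\sum_{n<a}\frac{g_{na}^2}{g_{aa}}+\sum_{n>b}\frac{g_{nb}^2}{g_{bb}}.
$$
The identity $\sum_n|g_{na}|^2=\im g_{aa}/\im z$ gives $|H'(z)|\le2/\im z$.
For $|z|\ge1$ we have $\|(J-z)^{-1}+z^{-1}\|\le1/(3|z|^2)$, which gives
$|H'(z)|\le|z|^{-3}$. Integrating along a vertical line we obtain
$$
h(z)\le1+2\log\frac1{|\im z|},\qquad0<|\im z|\le1.
$$
Now let $z$ be as in the statement and $\delta=\dist(z,\Sigma)$. The mean of
$\log(1/|\im\zeta|)$ over the circle $|\zeta-z|=\delta/2$ is at most
$\log(4/\delta)$. By subharmonicity $h(z)\le1+2\log(4/\delta)$. This is the
claim with $C_0=16e/\min p$.
\end{proof}

For an orthogonal projection $P$ in $l^2(\ZZ)$ with entries $P_{ab}$ write
$$
\tr_IP=\sum_{n\in I}P_{nn},\qquad
\cE_x(P)=\sum_{a<x\le b}|P_{ab}|^2.
$$
We call a site $x$ a \emph{cut} for $P$ if $\cE_x(P)\le1/40$.

\begin{lemma}\label{integer}
If $x<x'$ are cuts for $P$, then $\dist(\tr_{[x,x')}P,\ZZ)\le1/10$.
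\end{lemma}

\begin{proof}
Let $Q$ be the compression of $P$ to $I=[x,x')$. Then $0\le Q\le1$ and
$$
\tr(Q-Q^2)=\sum_{a\in I,\ b\notin I}|P_{ab}|^2\le\cE_x(P)+\cE_{x'}(P)
\le\frac1{20}.
$$
Each eigenvalue $s$ of $Q$ satisfies $\dist(s,\{0,1\})\le2s(1-s)$. It remains
to sum over the eigenvalues.
\end{proof}

We say that $F\subset\ZZ$ has density $\rho$ if both $\#(F\cap[0,n))/n$ and
$\#(F\cap[-n,0))/n$ tend to $\rho$. The next lemma is a discrete version of
F.~Riesz's rising sun lemma.

\begin{lemma}\label{sun}
Let $F$ have density $\rho$. Let $N:F\to\ZZ$ be nondecreasing, with
$N(x)/x\to\beta$ as $|x|\to\infty$, and let $w$ be a positive integer with
$2w\beta<\rho$. Then there is a set $F'\subset F$ of density $\rho-2w\beta$
with the following property. Put $D=F\setminus F'$. For every $x\in F'$ and
$n\ge1$ there are $x^\pm\in F$ such that $x^-\le x-n$, $x^+\ge x+n$ and
\begin{align*}
w\,(N(x^+)-N(x))&\le\#(D\cap(x,x+n)),\\
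w\,(N(x)-N(x^-))&\le\#(D\cap(x-n,x)).
\end{align*}
\end{lemma}

\begin{proof}
Enumerate $F=\{x_k\}_{k\in\ZZ}$ increasingly and put $S_k=k-wN(x_k)$. Then
$S_{k+1}\le S_k+1$, and $S_k/x_k\to\rho-w\beta>0$ as $|k|\to\infty$. Let
$F^+$ consist of those $x_k$ for which $S_l>S_k$ for all $l>k$.

For $v\in\ZZ$ let $k(v)$ be the last index with $S_k\le v$. Then
$S_{k(v)}=v$, and $v\mapsto x_{k(v)}$ is an increasing enumeration of $F^+$.
So $F^+$ has density $\rho-w\beta$.

Let $x=x_k\in F^+$, and let $x^+=x_l$ be the first point of $F$ that is not
less than $x+n$. The set $F\cap[x,x+n)$ has $l-k$ points. At those of them
which belong to $F^+$, the sequence $S$ takes distinct values in $[S_k,S_l)$.
Therefore
$$
\#\big((F\setminus F^+)\cap(x,x+n)\big)\ge(l-k)-(S_l-S_k)=w\,(N(x^+)-N(x)).
$$
Now apply the same construction to $F^+$ with the orientation of $\ZZ$
reversed, and call the resulting subset $F'$.
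\end{proof}

\section{Locally connected hull}

\begin{proof}[Proof of Theorem \ref{key}]
Write $L=L(y)$ and assume that the series converges.

\smallskip
\emph{Step 1. Preparation.} Since $y\in\Sigma$, we have $\delta_j\to0$.
Dropping finitely many intervals, we may assume that $W_0\subset(-1/2,1/2)$
and $t_j:=\log(1/\delta_{j+1})\ge1$. Put $j_0=0$, and let $j_{m+1}$ be the
least $j>j_m$ with $t_j>2t_{j_m}$. Keep only the intervals $W_{j_m}$ and set
$\tau_m=2t_{j_m}$. After renumbering,
\begin{equation}\label{tau}
\dist(\partial W_{j+1},\Sigma)\ge e^{-\tau_j},\qquad
\tau_{j+1}\ge2\tau_j,\qquad\sum_j\tau_j\nu(W_j)<\infty.
\end{equation}

For $\lambda\in\Sigma$ put $\phi_j(\lambda)=\log\dist(\lambda,\partial W_j)$.
These functions are continuous and negative on $\Sigma$. We claim that
\begin{equation}\label{phi}
\phi_j\ge\phi_k-\sum_{i=k}^{j-1}\tau_i\mathbf 1_{W_i},\qquad k<j.
\end{equation}
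If $\lambda\notin W_k$, then $\phi_j(\lambda)\ge\phi_k(\lambda)$. Otherwise
let $i$ be the largest index in $[k,j-1]$ with $\lambda\in W_i$. Either
$j=i+1$ or $\lambda\notin W_{i+1}$, and in both cases
$\phi_j(\lambda)\ge\phi_{i+1}(\lambda)\ge-\tau_i$. This proves \eqref{phi}.

By \eqref{tau} and \eqref{phi} the functions $\inf_{j\ge k}\phi_j$ are
$\nu$-integrable. They increase to $\log|\lambda-y|$ as $k\to\infty$. So, by
\eqref{thouless}, after dropping finitely many intervals the function
$$
f_*(\omega)=\int\inf_j\phi_j\,d\mu_0^\omega-\log p(\omega)
$$
is integrable and $\int f_*\,d\omega>3L/4$. By Birkhoff's theorem there are a
constant $C_1$ and a set $\Omega_*\subset G$ of measure at least $3/4$ such
that for $\omega\in\Omega_*$ and every interval $I$ of the form $[0,n)$ or
$[-n,0)$,
\begin{equation}\label{birk}
\sum_{m\in I}f_*(\omega+m\alpha)\ge\frac{3L}4\,\#I-C_1.
\end{equation}
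Now $f_*$, $\Omega_*$ and $C_1$ are fixed. Put
$$
w_j=\lceil28\tau_j/L\rceil,\qquad
C_2=C_0^2e^{4C_1}\sum_{m\ge1}me^{-Lm/4}.
$$
Dropping finitely many intervals once more, we arrange that
\begin{equation}\label{small}
C_2e^{-\tau_0}\le\frac1{100},\qquad\sum_{j\ge0}w_j\nu(W_j)\le\frac1{1000}.
\end{equation}

\smallskip
\emph{Step 2. The connected set.} Let $P_j(\omega)$ be the spectral
projection of $J(\omega)$ for $W_j$. It depends continuously on $\omega$ in
norm, because $\partial W_j$ does not meet $\Sigma$. The functions
$$
f(\omega)=\int\phi_1\,d\mu_0^\omega-\log p(\omega),\qquad
e(\omega)=\tr_{[-w_0,w_0)}P_0(\omega)
$$
are continuous on $G$, and $f\ge f_*$. By \eqref{small} the mean of $e$ is at
most $1/500$. Hence the set $\Omega=\{\omega\in\Omega_*:e(\omega)\le1/20\}$
has measure greater than $1/2$.

Since $G$ is locally connected, there is a connected neighborhood $B$ of $0$
such that
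$$
|f(\omega+t)-f(\omega)|\le\frac L4,\qquad
|e(\omega+t)-e(\omega)|\le\frac1{20}\qquad(\omega\in G,\ t\in B).
$$
By Birkhoff's theorem we can fix $\omega_0$ such that
$F_0=\{x\in\ZZ:\omega_0+x\alpha\in\Omega\}$ has a density, and this density
exceeds $1/2$. Write $P_j^t=P_j(\omega_0+t)$. Call $I$ \emph{adjacent} to $x$
if $I=[x,x+n)$ or $I=[x-n,x)$ for some $n\ge1$. By \eqref{birk}, for
$x\in F_0$, $t\in B$ and $I$ adjacent to $x$,
\begin{equation}\label{base}
\sum_{n\in I}f(\omega_0+t+n\alpha)\ge\frac L2\,\#I-C_1.
\end{equation}

\smallskip
\emph{Step 3. Induction.} We construct sets $F_0\supset F_1\supset\dots$,
where $F_j$ has density at least $1/2-2\sum_{i=1}^jw_i\nu(W_i)>1/4$. With
$D_j=F_{j-1}\setminus F_j$, the following will hold for all $x\in F_j$ and
\emph{all} $t\in B$:
\begin{itemize}
\item[(a$_j$)] $\tr_IP_j^t\le1/10$ if $I$ is adjacent to $x$ and $\#I\le w_j$;
\item[(b$_j$)] $\tr_IP_j^t\le1/10+\#(D_j\cap I)/w_j$ if $I$ is adjacent to $x$;
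\item[(c$_j$)] $x$ is a cut for $P_j^t$.
\end{itemize}
Properties (b$_j$) and (c$_j$) are required only for $j\ge1$. Property
(a$_0$) holds by the choice of $\Omega$ and $B$.

Suppose that $F_0,\dots,F_j$ are constructed. We first show that every
$x\in F_j$ is a cut for $P^t_{j+1}$, for every $t\in B$. Let $\Gamma$ be the
circle with diameter $W_{j+1}$. For $z\in\Gamma$ and $\lambda\in\Sigma$ we
have $\log|\lambda-z|\ge\phi_{j+1}(\lambda)\ge-\tau_j$.

Let $a<x\le b$. The interval $I=[a,b]$ is the union of two intervals adjacent
to $x$. The sets $D_i$ are disjoint, $\tau_i/w_i\le L/4$, and
$\sum_{i\le j}\tau_i\le2\tau_j$. So (b$_1$), \dots, (b$_j$) give
$$
\sum_{i=1}^j\tau_i\tr_IP_i^t\le\tau_j+\frac L4\,\#I.
$$
Together with \eqref{phi} and \eqref{base} this yields, for $z\in\Gamma$,
\begin{align*}
\sum_{n\in I}\ell_z(\omega_0+t+n\alpha)
&\ge\sum_{n\in I}f(\omega_0+t+n\alpha)-\sum_{i=1}^j\tau_i\tr_IP_i^t\\
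&\ge\frac L4\,\#I-2C_1-\tau_j.
\end{align*}
We apply Lemma \ref{green} and integrate the resolvent over $\Gamma$:
\begin{equation}\label{decay}
|(P^t_{j+1})_{ab}|\le C_0\exp\Big(2C_1+3\tau_j-\frac L4\,\#I\Big).
\end{equation}

Split the sum $\cE_x(P^t_{j+1})$ in two parts. The pairs with $a<x-w_j$ or
$b\ge x+w_j$ have $\#I>w_j$, and there are fewer than $m$ pairs with $\#I=m$.
By \eqref{decay} and \eqref{small} these pairs contribute at most
$$
C_0^2e^{4C_1+6\tau_j}\sum_{m>w_j}me^{-Lm/2}
\le C_2e^{6\tau_j-Lw_j/4}\le C_2e^{-\tau_j}\le\frac1{100}.
$$
For the remaining pairs we use $P^t_{j+1}\le P^t_j$, which gives
$|(P^t_{j+1})_{ab}|^2\le(P_j^t)_{aa}(P_j^t)_{bb}$. By (a$_j$) they also
contribute at most $1/100$. Thus $x$ is a cut for $P^t_{j+1}$.

Let $x<x'$ belong to $F_j$. The function $t\mapsto\tr_{[x,x')}P^t_{j+1}$ is
continuous on $B$. By Lemma \ref{integer} it stays within $1/10$ of $\ZZ$.
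As $B$ is connected, the nearest integer $N(x,x')\ge0$ does not depend on
$t$. For $x<x'<x''$ in $F_j$, the integers $N(x,x')+N(x',x'')$ and $N(x,x'')$
differ by at most $3/10$, so they are equal. Hence there is a nondecreasing
function $N:F_j\to\ZZ$ with
\begin{equation}\label{count}
\big|\tr_{[x,x')}P^t_{j+1}-(N(x')-N(x))\big|\le\frac1{10}
\qquad(x<x'\text{ in }F_j,\ t\in B).
\end{equation}
By unique ergodicity, $N(x)/x\to\nu(W_{j+1})$ as $|x|\to\infty$.

Apply Lemma \ref{sun} to $F_j$ and $N$ with $w=w_{j+1}$, which is allowed by
\eqref{small}, and put $F_{j+1}=F'$. This set has the required density, and
(c$_{j+1}$) has been proved. For $x\in F_{j+1}$, \eqref{count} gives
$$
\tr_{[x,x+n)}P^t_{j+1}\le N(x^+)-N(x)+\frac1{10},
$$
and similarly on the left of $x$. So (b$_{j+1}$) follows from Lemma
\ref{sun}. If $n\le w_{j+1}$, then the intervals $(x,x+n)$ and $(x-n,x)$ have
fewer than $w_{j+1}$ points. In this case the lemma forces $N(x^\pm)=N(x)$,
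which gives (a$_{j+1}$). The induction is complete.

\smallskip
\emph{Step 4. Contradiction.} Since $B$ is a neighborhood of $0$, there is
$R$ such that any $R$ consecutive integers contain an $n$ with $n\alpha\in B$.
Choose $j\ge1$ with $w_j\ge R$ and a point $x\in F_j$. Put
$X=\{x+n:n\alpha\in B\}$.

For $t=n\alpha$ we have $(P_j^t)_{ab}=(P_j^0)_{a+n,b+n}$. So by (c$_j$) every
point of $X$ is a cut for $P_j^0$. By (a$_j$), the trace of $P_j^0$ between
consecutive points of $X$ is at most $1/10$. The trace between any two points
of $X$ is within $1/10$ of an integer, so by induction it is at most $1/10$
as well. Dividing by the distance between the points and letting it grow, we
get $\nu(W_j)=0$. This is impossible, since $y$ belongs to the support of
$\nu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{box}]
Suppose that the first claim fails for some $K>1$. Take a small
$\epsilon_0\in(0,1)$ and put $\epsilon_{j+1}=\epsilon_j^K$. There are points
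$E_j^-\in(y-\epsilon_j,y)$ and $E_j^+\in(y,y+\epsilon_j)$ at distance at least
$\epsilon_{j+1}$ from $\Sigma$. Since $y\in\Sigma$, the intervals
$W_j=(E_j^-,E_j^+)$ are nested. Also $\delta_{j+1}\ge\epsilon_j^{K^2}$. The
numbers $\log(1/\epsilon_j)$ form a geometric progression, so
\begin{align*}
\sum_j\nu(W_j)\log\frac1{\delta_{j+1}}
&\le K^2\sum_j\nu((y-\epsilon_j,y+\epsilon_j))\log\frac1{\epsilon_j}\\
&\le\frac{K^3}{K-1}\int\log\frac1{|\lambda-y|}\,d\nu(\lambda).
\end{align*}
The last integral is finite by \eqref{thouless}. This contradicts Theorem
\ref{key}.

For the values of $\epsilon$ just found, at least $\epsilon^{1-K}/3$ intervals
of length $\epsilon^K$ are needed to cover $\Sigma$. So the upper box
dimension of $\Sigma$ is at least $1-1/K$ for every $K$. If this dimension is
less than one, then $L=0$ on $\Sigma$. The potential of $\nu$ is then constant
on $\Sigma$, which characterizes the equilibrium measure.
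\end{proof}

\begin{proof}[Proof of Corollary \ref{julia}]
Suppose that $G$ is locally connected. The Julia set is a Cantor repeller of
an expanding analytic map of the line. By bounded distortion it is porous, so
its upper box dimension is less than one. By Corollary \ref{box}, $\nu$ is
its equilibrium measure.

Let $m=\deg T$. By Brolin's theorem \cite{Br}, $\nu$ gives mass $m^{-n}$ to
each of the $m^n$ components of $T^{-n}([-1,1])$. So by \eqref{label} there is
a character with $\chi(\alpha)=e^{2\pi i/m^n}$. It maps $G$ onto a cyclic
group of order $m^n$. As $n$ is arbitrary, $G$ has infinitely many connected
components. But a compact locally connected space has only finitely many.
\end{proof}

\section{Proof of the main theorem}

In this section $G=\TT^d$, the frequency $\alpha$ is Diophantine with exponent
$\sigma$, and $p,q$ are H\"older continuous with exponent $\gamma$. We regard
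$\alpha$ as a vector in $\RR^d$, and functions on $\TT^d$ as periodic
functions on $\RR^d$. We begin with a well-known recurrence estimate.

\begin{lemma}\label{dense}
For $0<\eta<1$, every ball of radius $\eta/4$ in $\TT^d$ contains a point
$m\alpha$ with $0\le m\le C\eta^{-d-\sigma}$.
\end{lemma}

\begin{proof}
Let $\psi\ge0$ be a rescaled smooth bump function of mean one supported in the
ball. Then
$$
\Big|\sum_{m=0}^{R-1}\psi(m\alpha)-R\Big|
\le\sum_{k\ne0}\frac{|\hat\psi(k)|}{2\dist(k\cdot\alpha,\ZZ)}
\le C\eta^{-d-\sigma}.
$$
So the sum over $m$ is positive once $R>C\eta^{-d-\sigma}$.
\end{proof}

If $J(\omega)u=Eu$, then the matrix
$$
A(\omega,E)=\frac1{p_1}\begin{bmatrix}E-q_0&-1\\p_1^2&0\end{bmatrix}
\in SL_2(\RR)
$$
takes $(u_0,p_0u_{-1})$ to $(u_1,p_1u_0)$. Put
$A_n(\omega,E)=A(\omega+(n-1)\alpha,E)\cdots A(\omega,E)$. Then
\begin{equation}\label{inf}
L(E)=\inf_n\frac1n\int\log\|A_n(\omega,E)\|\,d\omega.
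\end{equation}
By Furman's theorem \cite{Fu}, for a continuous cocycle over a uniquely
ergodic map we have
\begin{equation}\label{furman}
\limsup_{n\to\infty}\frac1n\sup_\omega\log\|A_n(\omega,E)\|\le L(E).
\end{equation}

\begin{proof}[Proof of Theorem \ref{gaps}]
Write $L=L(y)$ and fix $0<\theta\le L/2$. The constants below may depend on
$\theta$, but not on $E$ or $n$.

By \eqref{furman} there is $n_0$ with
$\sup_\omega\|A_{n_0}(\omega,y)\|<e^{n_0(L+\theta)}$. This inequality persists
for $|E-y|<r$, with some $r\le1/4$. By submultiplicativity,
$\|A_n(\omega,E)\|\le Ce^{n(L+\theta)}$ for these $E$ and all $\omega,n$. A
telescoping sum then gives
\begin{equation}\label{holder}
\|A_n(\omega,E)-A_n(\omega',E)\|\le Ce^{n(L+2\theta)}|\omega-\omega'|^\gamma.
\end{equation}
Fix $E$ as in the statement, put $\delta=\dist(E,\Sigma)$, and omit $E$ from
the notation.

\smallskip
\emph{Step 1. The Weyl direction.} Let $u$ be the real solution of
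$J(\omega)u=Eu$ that is square summable at $+\infty$, normalized so that
$v=(u_0,p_0u_{-1})$ is a unit vector. Applying $J(\omega)-E$ to
$u\mathbf 1_{[0,\infty)}$ gives a vector whose only nonzero entries can be
$p_0u_0$ and $-p_0u_{-1}$. Hence $\sum_{n\ge0}u_n^2\le\delta^{-2}$, and
\begin{equation}\label{stable}
|A_n(\omega)v|\le1/\delta,\qquad n\ge1.
\end{equation}

The line spanned by $v$ is invariant under the cocycle, and it depends
continuously on $\omega$. Write $v=\pm(\cos\pi s(\omega),\sin\pi s(\omega))$
with a continuous $s:\RR^d\to\RR$. There is $k'\in\ZZ^d$ such that
$s(\omega+l)=s(\omega)+k'\cdot l$ for all $l\in\ZZ^d$.

The matrix $A(\omega)$ takes the vertical line to the horizontal one. So its
action on lines has an increasing lift $\tilde A_\omega:\RR\to\RR$, continuous
in $\omega$, with $\tilde A_\omega(1/2)=1$. This lift satisfies
$-1/2<\tilde A_\omega(s)-s<3/2$. The difference
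$s(\omega+\alpha)-\tilde A_\omega(s(\omega))$ is a continuous integer-valued
function, hence a constant. Therefore the periodic function
$s(\omega+\alpha)-s(\omega)$, whose mean is $k'\cdot\alpha$, has oscillation
at most $2$. It follows that
\begin{equation}\label{lift}
|s(\omega+m\alpha)-s(\omega)-m\,k'\cdot\alpha|\le2m,\qquad m\ge0.
\end{equation}
The mean of $\tilde A_\omega(s(\omega))-s(\omega)$ is the density of sign
changes of $u$. By Sturm's theorem it equals $\nu((E,\infty))$. So
$k'\cdot\alpha\equiv-k\cdot\alpha\bmod1$, that is, $k'=-k$. (This is the usual
proof of \eqref{label} on the torus \cite{DS}.)

\smallskip
\emph{Step 2. A ball without winding.} Let $n$ be the least positive integer
with $e^{n(L-\theta)}\ge4/\delta$. Since $L(E)>L-\theta$, by \eqref{inf} there
is $\omega_0$ with
$$
\|A_n(\omega_0)\|\ge e^{n(L-\theta)}\ge4/\delta.
$$
Define $\eta$ by $\eta^\gamma=ce^{-3\theta n}$. For a small constant $c$ we
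have $\eta<1$, and \eqref{holder} gives
$$
\|A_n(\omega)-A_n(\omega_0)\|\le\tfrac14\|A_n(\omega_0)\|,\qquad
|\omega-\omega_0|\le\eta.
$$
For such $\omega$, \eqref{stable} shows that the vector $v=v(\omega)$
satisfies $|A_n(\omega_0)v|\le\frac12\|A_n(\omega_0)\|$. So $v$ never spans
the direction most expanded by $A_n(\omega_0)$. Thus $s$ omits a value modulo
one on this ball, and
\begin{equation}\label{nowind}
|s(\omega)-s(\omega_0)|<1,\qquad|\omega-\omega_0|\le\eta.
\end{equation}

\smallskip
\emph{Step 3. Return to the ball.} By Lemma \ref{dense} there are
$0\le m\le C\eta^{-d-\sigma}$ and $l\in\ZZ^d$ such that $\xi=m\alpha-l$ lies
within $\eta/4$ of the point $3\eta k'/(4|k'|)$. Then $|\xi|\le\eta$ and
$k'\cdot\xi\ge|k'|\eta/2$. Moreover,
$$
s(\omega_0+m\alpha)-s(\omega_0)-m\,k'\cdot\alpha
=s(\omega_0+\xi)-s(\omega_0)-k'\cdot\xi.
$$
By \eqref{lift} and \eqref{nowind} we get $|k|\eta/2\le2m+1$, so
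$|k|\le C\eta^{-d-\sigma-1}$. The choice of $n$ gives
$e^n\le C\delta^{-2/L}$. Hence
$$
|k|\le C\delta^{-6\theta(d+\sigma+1)/(\gamma L)}.
$$
Taking $\theta$ small enough, we obtain the first claim.

Finally, let $L$ be continuous on $\RR$ and positive on $\Sigma$. Then the
estimate holds in a full neighborhood of each point of $\Sigma$. Finitely many
of these neighborhoods cover $\Sigma$, and they cover all but finitely many
gaps. It remains to apply the estimate at the midpoints of the gaps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{gaps} with $\kappa=1/(2d)$, and put
$$
\cG=\{E\in\RR:\ |E-y|<r,\ L(E)>L(y)-\theta\}.
$$
Note that $L>0$ on $\cG$. Distinct bounded gaps have distinct labels. So for
$\delta<1$ at most $C\delta^{-1/2}$ gaps, the two unbounded ones included,
contain a point of $\cG$ at distance at least $\delta$ from $\Sigma$. In each
gap the set where $\delta\le\dist(E,\Sigma)<2\delta$ has measure at most
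$2\delta$. Summing over dyadic values of $\delta$, we get
\begin{equation}\label{loss}
|\{E\in\cG:\ 0<\dist(E,\Sigma)<\delta\}|\le C\delta^{1/2}.
\end{equation}

Next we show that
\begin{equation}\label{fine}
|(y-\epsilon,y+\epsilon)\setminus\cG|=o(\epsilon),\qquad\epsilon\to0.
\end{equation}
By \eqref{thouless},
$$
\frac1{2\epsilon}\int_{y-\epsilon}^{y+\epsilon}L(E)\,dE-L(y)
=\int\Psi\Big(\frac{\lambda-y}\epsilon\Big)d\nu(\lambda),\qquad
\Psi(u)=\frac12\int_{-1}^1\log\Big|1-\frac tu\Big|\,dt.
$$
The function $\Psi$ is bounded below and tends to zero at infinity, and
$\nu(\{y\})=0$. By Fatou's lemma, the mean of $L$ over
$(y-\epsilon,y+\epsilon)$ is at least $L(y)-o(1)$. On the other hand, $L$ is
upper semicontinuous, so $L\le L(y)+o(1)$ on this interval. Chebyshev's
inequality now gives \eqref{fine}.

By Corollary \ref{box} with $K=3$, there are intervals $I_m$ with endpoint $y$
and lengths $\epsilon_m\to0$ on which $\dist(E,\Sigma)<\epsilon_m^3$. By
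\eqref{loss} and \eqref{fine},
$$
|I_m\setminus(\Sigma\cap\cG)|\le C\epsilon_m^{3/2}+o(\epsilon_m)=o(|I_m|).
$$
Since $L>0$ on $\cG$, the theorem is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Av} A. Avila, \emph{On the spectrum and Lyapunov exponent of limit
periodic Schr\"odinger operators}, Comm. Math. Phys. 288 (2009), 907--918.

\bibitem{BBM} J. Bellissard, D. Bessis, P. Moussa, \emph{Chaotic states of
almost periodic Schr\"odinger operators}, Phys. Rev. Lett. 49 (1982),
701--704.

\bibitem{Bo} J. Bourgain, \emph{On the spectrum of lattice Schr\"odinger
operators with deterministic potential}, J. Anal. Math. 87 (2002), 37--75.

\bibitem{Br} H. Brolin, \emph{Invariant sets under iteration of rational
functions}, Ark. Mat. 6 (1965), 103--144.

\bibitem{CS} W. Craig, B. Simon, \emph{Subharmonicity of the Lyaponov index},
Duke Math. J. 50 (1983), 551--560.

\bibitem{DFZ} D. Damanik, J. Fillman, Z. Zhang, \emph{Johnson--Schwartzman gap
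labelling for ergodic Jacobi matrices}, J. Spectr. Theory 13 (2023), 297--318.

\bibitem{DGSV} D. Damanik, M. Goldstein, W. Schlag, M. Voda,
\emph{Homogeneity of the spectrum for quasi-periodic Schr\"odinger operators},
J. Eur. Math. Soc. 20 (2018), 3073--3111.

\bibitem{DS} F. Delyon, B. Souillard, \emph{The rotation number for finite
difference operators and its properties}, Comm. Math. Phys. 89 (1983),
415--426.

\bibitem{FV} Y. Forman, T. VandenBoom, \emph{Localization and Cantor spectrum
for quasiperiodic discrete Schr\"odinger operators with asymmetric, smooth,
cosine-like sampling functions}, arXiv:2107.05461.

\bibitem{Fu} A. Furman, \emph{On the multiplicative ergodic theorem for
uniquely ergodic systems}, Ann. Inst. H. Poincar\'e Probab. Statist. 33
(1997), 797--815.

\bibitem{GSV} M. Goldstein, W. Schlag, M. Voda, \emph{On the spectrum of
multi-frequency quasiperiodic Schr\"odinger operators with large coupling},
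Invent. Math. 217 (2019), 603--701.

\bibitem{HJ} B. Hatino\u glu, S. Jitomirskaya, \emph{Capacity and measure
approximations for Schr\"odinger operators}, arXiv:2606.31051.

\bibitem{JM} S. Jitomirskaya, R. Mavi, \emph{Continuity of the measure of the
spectrum for quasiperiodic Schr\"odinger operators with rough potentials},
Comm. Math. Phys. 325 (2014), 585--601.

\bibitem{JoM} R. Johnson, J. Moser, \emph{The rotation number for almost
periodic potentials}, Comm. Math. Phys. 84 (1982), 403--438.

\bibitem{LYZZ} M. Leguil, J. You, Z. Zhao, Q. Zhou, \emph{Asymptotics of
spectral gaps of quasi-periodic Schr\"odinger operators}, arXiv:1712.04700.

\bibitem{PVY} F. Peherstorfer, A. Volberg, P. Yuditskii, \emph{Limit periodic
Jacobi matrices with a prescribed $p$-adic hull and a singular continuous
spectrum}, Math. Res. Lett. 13 (2006), 215--230.

\bibitem{Po} J. P\"oschel, \emph{Examples of discrete Schr\"odinger operators
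with pure point spectrum}, Comm. Math. Phys. 88 (1983), 447--463.

\bibitem{Si} B. Simon, \emph{Equilibrium measures and capacities in spectral
theory}, Inverse Probl. Imaging 1 (2007), 713--772.

\bibitem{Sin} Ya. G. Sinai, \emph{Anderson localization for one-dimensional
difference Schr\"odinger operator with quasiperiodic potential}, J. Statist.
Phys. 46 (1987), 861--909.

\bibitem{Te} G. Teschl, \emph{Jacobi Operators and Completely Integrable
Nonlinear Lattices}, Amer. Math. Soc., Providence, 2000.

\bibitem{Th} D. J. Thouless, \emph{Quantization of particle transport}, Phys.
Rev. B 27 (1983), 6083--6087.

\bibitem{WY} Y. Wang, J. You, \emph{Examples of discontinuity of Lyapunov
exponent in smooth quasiperiodic cocycles}, Duke Math. J. 162 (2013),
2363--2412.

\bibitem{WZ} Y. Wang, Z. Zhang, \emph{Cantor spectrum for a class of $C^2$
quasiperiodic Schr\"odinger operators}, Int. Math. Res. Not. (2017),
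2300--2336.

\end{thebibliography}

\end{document}
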